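\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\s}{\subseteq}
\newcommand{\res}{{\restriction}}
\DeclareMathOperator{\dom}{dom}

\title{Two colors on an uncountable set, with continuum $\aleph_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From a measurable cardinal we obtain a model in which $2^{\aleph_0}=\aleph_2$ and
every coloring of the pairs of reals by finitely many colors takes at most two
colors on some uncountable set. Thus $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent
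with the least possible value of the continuum. In the same model, every coloring of
the pairs of reals by countably many colors is determined, on an uncountable set, by
one fixed countable partition.
\end{abstract}

\maketitle

\section{Introduction}

Sierpi\'nski \cite{Si} colored the pairs of reals with two colors so that both appear
on every uncountable set. Erd\H os and Hajnal \cite[Problem 15(a)]{EH} asked whether
this can be done with three colors, that is, whether
$2^{\aleph_0}\nrightarrow[\aleph_1]^2_3$. It can if the continuum hypothesis holds;
indeed $\aleph_1\nrightarrow[\aleph_1]^2_{\aleph_1}$ is a theorem of ZFC
\cite{To87}.

Write $\theta\to[\lambda]^2_{n,2}$ if every $c:[\theta]^2\to n$ takes at most two
values on the pairs from some set of size $\lambda$. Shelah \cite{Sh88} proved from
large cardinals that $2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent, in a model with a
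very large continuum; see also \cite{Sh00}. Recently \cite{Sh26} he brought the
continuum below $\aleph_\omega$ and removed the large cardinals: it is consistent
that $2^{\aleph_0}=\aleph_6$ and $\aleph_5\to[\aleph_2]^2_{n,2}$ for all finite $n$.
This leaves the question, recorded in \cite{EP}, whether
$2^{\aleph_0}\to[\aleph_1]^2_3$ is consistent with $2^{\aleph_0}=\aleph_2$. We show
that it is.

The result is most naturally stated in the language of Ramsey theory over partitions
\cite{CKS,KRS1,KRS2}. A set $H$ is \emph{$c$-homogeneous over} a partition $\pi$ if
there is a function $\tau$ with $c=\tau\circ\pi$ on $[H]^2$. The relation
$\theta\to_\pi(\lambda)^2_\mu$ says that every $c:[\theta]^2\to\mu$ has such a set of
size $\lambda$. Given an injective sequence $\vec x=\langle x_\xi\rangle$ of elements
of $2^\omega$, put, for $\xi<\eta$,
\[
\sigma(\xi,\eta)=x_\xi(\Delta),\qquad \pi(\xi,\eta)=x_\xi\res(\Delta+1),
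\qquad\text{where }\Delta=\min\{n:x_\xi(n)\ne x_\eta(n)\}.
\]
So $\sigma$ is Sierpi\'nski's partition into two cells, and $\pi$ refines it into
countably many cells.

\begin{thm}\label{main}
Let $\kappa$ be measurable. There is a forcing extension in which
$2^{\aleph_0}=\aleph_2=\kappa$ and, for every injective sequence
$\langle x_\xi:\xi<\omega_2\rangle$ in $2^\omega$:
\begin{enumerate}
\item[(a)] $\aleph_2\to_\sigma(\aleph_1)^2_n$, and hence
$\aleph_2\to[\aleph_1]^2_{n,2}$, for every finite $n$;
\item[(b)] $\aleph_2\to_\pi(\aleph_1)^2_{\aleph_0}$.
\end{enumerate}
In particular, $2^{\aleph_0}=\aleph_2$ and $2^{\aleph_0}\to[\aleph_1]^2_3$ hold
together.
\end{thm}

No parameter in $2^{\aleph_0}=\aleph_2\to[\aleph_1]^2_{n,2}$ can be improved. The
continuum cannot be $\aleph_1$ \cite{To87}. Two colors cannot be reduced to one
\cite{Si}. The set cannot be required to have size $\aleph_2$, because
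$2^{\aleph_0}\nrightarrow[2^{\aleph_0}]^2_{\aleph_0}$ \cite{GS}. Pairs cannot be
replaced by triples, because $\aleph_2\nrightarrow[\aleph_1]^3_{\aleph_0}$
\cite{To94}. We do not know whether a large cardinal is necessary.

\subsection*{The method}
We collapse $\kappa$ to $\aleph_2$ by an iteration with finite conditions, using a
variant of Neeman's side conditions \cite{Ne}. Each stage is generically declared
\emph{active} or \emph{passive}. We maintain that the quotient over every passive
stage is strongly proper in Mitchell's sense \cite{Mi}. At an active stage $\delta$
this yields an ideal on $\delta$ whose typical points look like mutually generic
Cohen reals to a countable model. We use the ideal to choose two colors, by means of
saturated pairs of positive sets. This notion is taken from Raghavan and Todorcevic
\cite{RT}, and Shelah's proofs use a similar choice of two colors. We then add an
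uncountable set with these two colors.

The main difficulty is to add this set without losing strong properness over the
earlier passive stages. For this, a condition carries, besides finitely many points
of the set, finitely many \emph{virtual points}, represented by positive sets. When a
condition is reflected into a countable model, each point outside the model becomes a
virtual point. The genericity of the original points then lets us match them with
their virtual copies again.

\subsection*{Conventions}
Stronger conditions are smaller. An \emph{$\in$-chain} is a set linearly ordered by
$\in$. $\mathrm{ZFC}^-$ is ZFC without Power Set, formulated with Collection and the
well-ordering principle. We use only basic facts about forcing, elementary submodels
and normal measures.

\section{The iteration}

Fix a measurable cardinal $\kappa$. Let $\Lambda$ be the set of inaccessible
$\beta<\kappa$ with $V_\beta\prec V_\kappa$, and let $\cM$ be the set of countable
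$N\prec V_\kappa$. If $N\in\cM$ and $\beta\in\Lambda\cap N$, then
$N\cap V_\beta\in\cM\cap V_\beta$. If $N\in N'$ are in $\cM$, then $N\s N'$.

We define posets $\PP_\gamma\s V_\gamma$ by recursion on
$\gamma\in\Lambda\cup\{\kappa\}$. Suppose that $\delta\in\Lambda$ and that
$\PP_\delta$ has been defined. A \emph{base at $\delta$} is a pair $(K,U)$ such that
$K$ is a transitive model of $\mathrm{ZFC}^-$ of size $\delta$, closed under
$\omega$-sequences, with $V_\delta,\PP_\delta,U\in K$, and
\[K\models\text{``$U$ is a normal measure on $\delta$''}.\]
For a base $(K,U)$ and a $\PP_\delta$-generic $G$, Definition~\ref{defQ} below gives
a poset $\QQ\s K[G]$. For now, all that matters is that each $q\in\QQ$ has as a
component a finite set $\cN_q$ of countable elementary submodels of $K$, which grows
when $q$ is extended.

\begin{defn}
A condition in $\PP_\gamma$ is a triple $p=(\Sigma_p,\cC_p,w_p)$ satisfying
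(P1)--(P3).
\begin{enumerate}
\item[(P1)] $\Sigma_p$ is a finite subset of $\{0\}\cup(\Lambda\cap\gamma)$
containing $0$, $\cC_p$ is a finite subset of $\cM\cap V_\gamma$, and $w_p$ is a
function with $\dom w_p\s\Sigma_p\setminus\{0\}$.
\end{enumerate}
The elements of $\Sigma_p$ are the \emph{stages} of $p$. Those in $\dom w_p$ are
\emph{active} and the others are \emph{passive}. The \emph{block} $\cC_p(\beta)$ of a
stage $\beta$ is the set of $N\in\cC_p$ for which $\beta$ is the largest stage with
$N\notin V_\beta$. For a stage $\beta>0$ let
$p\res\beta=(\Sigma_p\cap\beta,\ \cC_p\cap V_\beta,\ w_p\res\beta)$.
\begin{enumerate}
\item[(P2)] Each block is an $\in$-chain. If $N\in\cC_p(\beta)$ and $\beta>0$, then
$\beta\in N$ and $N\cap V_\beta\in\cC_p$.
\item[(P3)] If $\delta$ is active, then $w_p(\delta)=(K,U,\dot q)$, where $(K,U)$ is
a base at $\delta$ and $\dot q\in K$ is a $\PP_\delta$-name, which we denote by
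$p(\delta)$. We require that $K,U\in N$ for all $N\in\cC_p(\delta)$, that
$p\res\delta\in\PP_\delta$, and that $p\res\delta$ forces
\[\dot q\in\QQ\quad\text{and}\quad N\cap K\in\cN_{\dot q}\text{ for all }
N\in\cC_p(\delta).\]
\end{enumerate}
Let $r\le p$ if $\Sigma_r\supseteq\Sigma_p$, $\cC_r\supseteq\cC_p$,
$\Sigma_p\cap\dom w_r=\dom w_p$, and at each active stage $\delta$ of $p$ the two
conditions have the same base and $r\res\delta\Vdash r(\delta)\le p(\delta)$.
\end{defn}

Put $\PP=\PP_\kappa$, so that $\PP_\gamma=\PP\cap V_\gamma$. Let $\PP_0$ consist of
the trivial condition $(\{0\},\emptyset,\emptyset)$, and let $p\res0$ be that
condition. For $\beta\in\Lambda$, the sets $\Lambda\cap\beta$ and $\cM\cap V_\beta$
can be computed with $V_\beta$ in place of $V_\kappa$. Hence $\PP_\beta$ is definable
from $\beta$ in $V_\kappa$, and belongs to every $N\in\cM$ with $\beta\in N$.

Two facts are immediate from the definition. First, if $p\in V_\beta$ and
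$\beta\in\Lambda\cap\gamma$, we can extend $p$ by adding $\beta$ as a passive stage.
Second, if $\beta$ is a stage of $p$ and $u\le p\res\beta$ in $\PP_\beta$, then
replacing $p\res\beta$ by $u$ gives a common extension $u^\frown p$ of $u$ and $p$.

Let $G$ be $\PP_\gamma$-generic. The (active, passive) stages of $G$ are those of its
members, and $\cC_G=\bigcup_{p\in G}\cC_p$. By the second fact, if $\beta$ is a stage
of $G$, then $G_\beta=G\cap\PP_\beta$ is $\PP_\beta$-generic.

The following two propositions are the main properties of the iteration.

\begin{prop}[Adding models]\label{cap}
Let $s\in\PP_\gamma$, and let $N_0\in\dots\in N_m$ be members of $\cM\cap V_\gamma$
with $s\in N_0$. Let $\beta$ be a stage of $s$, and let $u\le s\res\beta$ in
$\PP_\beta$. If $\beta>0$, assume that $N_l\cap V_\beta\in\cC_u$ for all $l$. If
$\beta$ is active with base $(K,U)$, let $\dot q\in K$ be a name such that $u$ forces
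$\dot q\le s(\beta)$ and $N_l\cap K\in\cN_{\dot q}$ for all $l$.

Then there is $r\le s$ such that $r\res\beta=u$, $r(\beta)=\dot q$ if $\beta$ is
active, and $\cC_r$ contains $N_l$ and $N_l\cap V_\varepsilon$ for all $l$ and all
stages $\varepsilon>\beta$ of $s$.
\end{prop}

In particular, taking $\beta=0$, any $N\in\cM\cap V_\gamma$ can be added to any
condition that belongs to $N$.

\begin{prop}[Strong genericity]\label{sg}
Let $G$ be $\PP_\gamma$-generic, let $N\in\cC_G$, and let $\alpha\in N$ be a passive
stage of $G$. Then $G$ meets every $D\in V[G_\alpha]$ that is a dense subset of
\[
P(N,\alpha)=\{s\in\PP_\gamma\cap N:\alpha\text{ is a passive stage of $s$ and }
s\res\alpha\in G_\alpha\}.
\]
\end{prop}

In particular, taking $\alpha=0$, the set $G\cap N$ meets every $D\in V$ such that
$D\cap N$ is dense in $\PP_\gamma\cap N$.

We prove both propositions by simultaneous induction on $\gamma$.
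Sections~\ref{ideal} and~\ref{clique} concern a fixed $\delta\in\Lambda$. Their
definitions do not depend on the propositions, and their lemmas assume the
propositions for $\PP_\delta$ only. Section~\ref{induction} carries out the induction
step.

\section{The ideal at an active stage}\label{ideal}

Fix $\delta\in\Lambda$, a base $(K,U)$ at $\delta$, and a filter $G$ that is
$\PP_\delta$-generic over $V$. ``Almost all $\beta$'' refers to $U$. By normality,
$\Lambda\cap\delta\in U$, and a function $f\in K$ with $f(\beta)\in V_\beta$ for
almost all $\beta$ is constant on a set in $U$.

A \emph{node} is a countable $M\prec K$ from $V$ such that
$V_\delta,\PP_\delta,U\in M$ and $M\cap V_\delta\in\cC_G$. A node belongs to $K$ and
is countable there. By Proposition~\ref{sg}, $G\cap M$ meets all dense subsets of
$\PP_\delta$ that belong to $M$. Therefore
\[M[G]\prec K[G],\qquad M[G]\cap K=M,\]
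and every first-order statement over $K[G]$ about the values of names in $M$ is
decided by a member of $G\cap M$. By Proposition~\ref{cap} and density, every element
of $K[G]$ belongs to $M[G]$ for some node $M$.

Let $S$ be the set of passive stages of $G$. A set $A\s\delta$ in $K[G]$ is
\emph{null} if $A\cap S\cap X=\emptyset$ for some $X\in U$, and \emph{positive}
otherwise. Positive sets are ordered by inclusion. Bounded sets are null, and
$\delta$ is positive by density.

For a node $M$ let $X_M=\bigcap(U\cap M)$, a member of $U$. By elementarity,
\begin{equation}\label{avoid}
S\cap X_M\text{ is disjoint from every null set in }M[G].
\end{equation}
A family that is countable in $K[G]$ is contained in some $M[G]$. So the null sets
form a $\sigma$-ideal in $K[G]$.

Let $\beta\in X_M$. For $X\in M$ with $X\s\delta$, we have $\beta\in X$ if and only
if $X\in U$. In particular $\beta\in\Lambda$ and $M\cap V_\delta\s V_\beta$. Put
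\[M^\beta=\{f(\beta):f\in M,\ f:\delta\to V_\delta\}.\]
By the Tarski--Vaught test $M^\beta\prec V_\delta$, so $M^\beta\in\cM\cap V_\delta$.
Moreover
\begin{equation}\label{endext}
\beta\in M^\beta\quad\text{and}\quad M^\beta\cap V_\beta=M\cap V_\delta .
\end{equation}
Indeed, if $f\in M$ and $f(\beta)\in V_\beta$, then $f(\beta')\in V_{\beta'}$ for
almost all $\beta'$. So $f$ is constant on a set in $U\cap M$, and $f(\beta)\in M$.
The rest follows by considering the identity and constant functions. Define
\[\Gamma_M=\{\beta\in S\cap X_M:M^\beta\in\cC_G\}\in K[G].\]

A \emph{pattern} with \emph{root} $u$ is a function $f:\delta\to\PP_\delta$ in $K$
such that, for almost all $\beta$, $\beta$ is a passive stage of $f(\beta)$ and
$f(\beta)\res\beta=u$. Let $A_f=\{\beta:f(\beta)\in G\}$. The \emph{trivial pattern},
with $f(\beta)=(\{0,\beta\},\emptyset,\emptyset)$ for $\beta\in\Lambda\cap\delta$ and
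trivial values elsewhere, belongs to every node and has $A_f\supseteq S$.

\begin{lem}\label{pattern}
Let $f$ be a pattern with root in $G$.
\begin{enumerate}
\item[(a)] $A_f$ is positive.
\item[(b)] Let $\dot A\in K$ be a name with $\dot A^G\cap A_f$ positive. There is a
pattern $f'$ with root in $G$ such that $f'(\beta)\le f(\beta)$ and
$f'(\beta)\Vdash\beta\in\dot A$ for almost all $\beta$. If $f$ and $\dot A$ belong to
a node $M$, we can take $f'\in M$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $X\in U$ and let $u$ extend the root. For almost all $\beta$, the condition
$u^\frown f(\beta)$ is defined and forces $\beta\in A_f\cap S\cap X$. Now use
density.

(b) Let $p\in G$ force that $\dot A\cap A_f$ is positive, and let $p'\le p$. Let
$X\in K$ be the set of $\beta$ for which some common extension of $p'$ and $f(\beta)$
has $\beta$ as a passive stage and forces $\beta\in\dot A$. Since $p'$ forces
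$\dot A\cap A_f\cap S\s X$, we have $X\in U$. In $K$, choose such an extension
$f'(\beta)$ for each $\beta\in X$. By normality this gives a pattern, and its root
extends $p'$. So the roots of suitable patterns are dense below $p$, and one of them
is in $G$. The last assertion follows from $M[G]\prec K[G]$ and $M[G]\cap K=M$.
\end{proof}

For a node $M$, let $\BB_M$ be the set of names in $M$ whose values are positive
sets, preordered by inclusion of the values. This is a copy of the poset of positive
sets in $M[G]$, and it belongs to $V[G\cap M]$. For $\beta\in\Gamma_M$ we have
$G\cap M=G_\beta\cap M$, so $\BB_M\in V[G_\beta]$. Put
\[g(M,\beta)=\{\dot A\in\BB_M:\beta\in\dot A^G\}.\]

\begin{lem}\label{trace}
Let $M$ be a node.
\begin{enumerate}
\item[(a)] If $A\in M[G]$ is positive, then so is $A\cap\Gamma_M$.
\item[(b)] If $\beta\in\Gamma_M$, then $g(M,\beta)$ is a $\BB_M$-generic filter over
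$V[G_\beta]$.
\item[(c)] Let $A\s\Gamma_M$ be positive and let $A\s Y\in M[G]$. There is a positive
$Y'\s Y$ in $M[G]$ such that every positive subset of $Y'$ in $M[G]$ has positive
intersection with $A$.
\end{enumerate}
\end{lem}

We call a set $Y'$ as in (c) a \emph{reduction} of $A$ to $M$.

\begin{proof}
(a) Let $\dot A\in M$ name $A$. Apply Lemma~\ref{pattern}(b) to the trivial pattern
to get a pattern $f\in M$, with root in $G$, such that
$f(\beta)\Vdash\beta\in\dot A$ for almost all $\beta$. Choose $u_0\in G$ below the
root with $M\cap V_\delta\in\cC_{u_0}$. Given $u\le u_0$ and $X\in U$, choose
$\beta\in X\cap X_M$ with $u\in V_\beta$. By \eqref{endext}, Proposition~\ref{cap}
applies to the condition $f(\beta)$, the model $M^\beta$, the passive stage $\beta$,
and $u$. It gives $r\le u,f(\beta)$ with $M^\beta\in\cC_r$. This $r$ forces
$\beta\in\dot A\cap\Gamma_M\cap X$. Now use density.

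(b) By \eqref{avoid}, $g(M,\beta)$ is a filter. Let $D\in V[G_\beta]$ be dense in
$\BB_M$. The set
\[D'=\{s\in P(M^\beta,\beta):s\Vdash\beta\in\dot A\text{ for some }\dot A\in D\}\]
is in $V[G_\beta]$. By Proposition~\ref{sg}, it is enough to show that $D'$ is dense
in $P(M^\beta,\beta)$.

Let $s\in P(M^\beta,\beta)$, and write $s=f(\beta)$ with $f:\delta\to\PP_\delta$ in
$M$. By \eqref{endext}, $s\res\beta\in M$. Since $\beta\in X_M$, it follows that $f$
is a pattern with root $s\res\beta\in G$. So $A_f\in M[G]$ is positive, and there is
$\dot A\in D$ with $\dot A^G\s A_f$. Take $f'\in M$ as in Lemma~\ref{pattern}(b).
Again because $\beta\in X_M$, the condition $f'(\beta)\in M^\beta$ extends $s$ and
forces $\beta\in\dot A$, and $f'(\beta)\res\beta$ is the root of $f'$. Hence
$f'(\beta)\in D'$.

(c) Suppose not. Then the family $D$ of positive $B\in M[G]$ with $A\cap B$ null is
dense among the positive sets in $M[G]$. It belongs to $K[G]$ and is countable there.
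Choose a node $M'$ with $M,D\in M'[G]$. The set of names in $\BB_M$ with value in $D$
belongs to $V[G\cap M']$, and so to $V[G_\beta]$ for every sufficiently large
$\beta\in\Gamma_M$. By (b), all such $\beta$ lie in $\bigcup D$. Thus $A$ is covered
by a bounded set and the null sets $A\cap B$ for $B\in D$, a contradiction.
\end{proof}

We shall often use the following case of (b). Suppose that $A\in M[G]$ and
$\beta\in A\cap\Gamma_M$, and that $\mathcal D$ is a family of positive sets that is
dense below $A$ and definable over $K[G]$ from parameters in $M[G]$. Then $\beta$
belongs to a member of $\mathcal D\cap M[G]$.

\section{The forcing at an active stage}\label{clique}

We keep the setting of Section~\ref{ideal}. A \emph{graph} is a set
$E\s[\delta]^2$ in $K[G]$, and $E(\xi)=\{\eta:\{\xi,\eta\}\in E\}$. A pair $(A,B)$ of
positive sets is \emph{$E$-saturated} if
\[
\{\xi\in A:E(\xi)\cap B'\text{ is null}\}\text{ is null for every positive }B'\s B.
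\]
It is \emph{$E$-good} if both $(A,B)$ and $(B,A)$ are $E$-saturated. Both properties
persist when $E$ is enlarged, and when $A$ and $B$ are shrunk to positive subsets.

A \emph{rich system} is a pair $\rho=(A_*,\cE)\in K[G]$, where $A_*$ is positive and
$\cE$ is a nonempty set of graphs, countable in $K[G]$, with the following property:
for every $E\in\cE$ and every positive $A\s A_*$, there are $E'\supseteq E$ in $\cE$
and an $E'$-good pair of subsets of $A$. For example, $(\delta,\{[\delta]^2\})$ is a
rich system.

Let $M$ be a node with $\rho\in M[G]$, so that $\cE\s M[G]$. Let $Z_M$ be the set of
$\beta\in\Gamma_M$ such that $E(\beta)\cap B\cap\Gamma_M$ is positive whenever
$E\in\cE$, $(A,B)\in M[G]$ is $E$-saturated, and $\beta\in A$. By
Lemma~\ref{trace}(a), each of these countably many requirements removes only a null
set. So $\Gamma_M\setminus Z_M$ is null, and for $E\in\cE$:
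\begin{equation}\label{win}
\text{if $(A,B)\in M[G]$ is $E$-saturated and $\beta\in A\cap Z_M$, then
$E(\beta)\cap B\cap Z_M$ is positive.}
\end{equation}
We suppress the dependence of $Z_M$ on $\rho$. If $M'$ is a node with $M\in M'$, then
$M[G]$ and $Z_M$ belong to $M'[G]$, by definability.

\begin{defn}\label{defQ}
A condition in $\QQ$ is a tuple $q=(\rho,E,\cN,F,\langle A_t:t\in T\rangle)$, where
$\rho=(A_*,\cE)$ is a rich system, $E\in\cE$, $\cN$ is a finite $\in$-chain of nodes
$M$ with $\rho\in M[G]$, $F\s\delta$ and $T\s\omega$ are finite, and each $A_t$ is a
positive set.

The elements of $F$ are the \emph{points} of $q$, and the elements of $T$ are its
\emph{virtual points}. A \emph{vertex} is a member of the disjoint union of $F$ and
$T$. A point $\xi$ \emph{lies in} a set $Y$ if $\xi\in Y$, and a virtual point $t$
\emph{lies in} $Y$ if $A_t\s Y$. A vertex is \emph{outside} $M$ if it is virtual or
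is a point not in $M$. We require:
\begin{enumerate}
\item[(Q1)] If $\xi<\eta$ are points, some $M\in\cN$ has $\xi\in M$ and
$\eta\notin M$.
\item[(Q2)] Every vertex lies in $A_*$. If $\xi$ is a point, every other vertex lies
in $E(\xi)$.
\item[(Q3)] If $M\in\cN$, every vertex outside $M$ lies in $Z_M$.
\item[(Q4)] If $t\ne t'$ are virtual points, then $(A_t,A_{t'})$ is $E$-good.
\item[(Q5)] If $M\in\cN$ and $v\ne v'$ are vertices outside $M$, there is an $E$-good
pair $(B,B')\in M[G]$ such that $v$ lies in $B$ and $v'$ lies in $B'$.
\end{enumerate}
We write $E_q,\cN_q,F_q,T_q,A^q_t$ for the components of $q$. Let $q'\le q$ if they
have the same rich system, $E_{q'}\supseteq E_q$, $\cN_{q'}\supseteq\cN_q$,
$F_{q'}\supseteq F_q$, $T_{q'}\supseteq T_q$, and $A^{q'}_t\s A^q_t$ for all
$t\in T_q$.
\end{defn}

By (Q2), $[F_q]^2\s E_q$. Shrinking the sets $A_t$ to positive subsets always gives a
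stronger condition.

\begin{lem}\label{addnode}
Let $M$ be a node and $q\in\QQ\cap M[G]$. Obtain $q+M$ from $q$ by adding $M$ to
$\cN_q$ and replacing each $A^q_t$ by $A^q_t\cap Z_M$. Then $q+M$ is a condition
extending $q$. It belongs to $M'[G]$ for every node $M'$ with $M\in M'$.
\end{lem}

\begin{proof}
The sets $A^q_t\cap Z_M$ are positive by Lemma~\ref{trace}(a). All nodes and points
of $q$ belong to $M$. So the only vertices outside $M$ are virtual, and the pairs
$(A^q_t,A^q_{t'})$ witness (Q5) for $M$. The rest is immediate.
\end{proof}

The next lemma is the combinatorial core of the proof.

\begin{lem}\label{amalg}
Let $q\in\QQ$ and $M\in\cN_q$, and let $\beta_1<\dots<\beta_k$ list
$F_q\setminus M$. There are $\bar q\in\QQ\cap M[G]$ and distinct virtual points
$t_1,\dots,t_k$ of $\bar q$ such that:
\begin{enumerate}
\item[(a)] $\cN_{\bar q}=\cN_q\cap M$, and $\beta_i\in A^{\bar q}_{t_i}$ for all $i$;
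\item[(b)] if $q'\le\bar q$ is in $M[G]$ and $\beta_i\in A^{q'}_{t_i}$ for all $i$,
then $q'$ is compatible with $q$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix witnesses for all instances of (Q5) in $q$. For each vertex $v$ outside $M$, let
$Y_v$ be the intersection of the following finitely many sets:
\begin{itemize}
\item $A_*$, and $E_q(\xi)$ for $\xi\in F_q\cap M$;
\item $Z_L$ for $L\in\cN_q\cap M$;
\item the side corresponding to $v$ of each witness for an instance of (Q5) that
involves $v$ and a node in $(\cN_q\cap M)\cup\{M\}$.
\end{itemize}
Then $Y_v\in M[G]$ and $v$ lies in $Y_v$. The set $Y_v$ is positive, by \eqref{avoid}
if $v$ is a point.

Choose distinct $t_1,\dots,t_k\in\omega\setminus T_q$. Let $\bar q$ have the rich
system and graph of $q$, the nodes $\cN_q\cap M$, the points $F_q\cap M$, and the
virtual points $T_q\cup\{t_1,\dots,t_k\}$. Put $A^{\bar q}_{t_i}=Y_{\beta_i}$. For
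$t\in T_q$, let $A^{\bar q}_t\s Y_t$ be a reduction of $A^q_t$ to $M$. A node of $q$
that separates two points of $M$ belongs to $M$, so (Q1) holds. The choice of the
sets $Y_v$ gives (Q2)--(Q5). Thus $\bar q\in\QQ\cap M[G]$, and (a) holds.

Let $q'$ be as in (b), and write $A'_t=A^{q'}_t$. All nodes and points of $q'$ belong
to $M$. Let $L_0$ be the least member of the chain $\cN_{q'}\cup\{M\}$.

\smallskip
\emph{Step 1: separating $\beta_i$ from $t_i$.}
We find graphs $E_{q'}=E_0\s E_1\s\dots\s E_k$ in $\cE$ and $E_i$-good pairs
$(C_i,C'_i)\in L_0[G]$ such that
\[\beta_i\in C_i\quad\text{and}\quad C'_i\cap A'_{t_i}\text{ is positive}.\]
Suppose $E_{i-1}$ is given. Call a pair \emph{suitable} if it is $E$-good for some
$E\supseteq E_{i-1}$ in $\cE$.

Assume first that $L_0=M$. By richness, the first coordinates of suitable pairs of
subsets of $A'_{t_i}$ are dense below $A'_{t_i}$. By Lemma~\ref{trace}(b), $\beta_i$
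belongs to one that is in $M[G]$. By elementarity the second coordinate can be chosen
in $M[G]$ too.

Assume now that $L_0\in M$. Let $Y\in M[G]$ be the union of all $C$ such that some
suitable pair $(C,C')\in L_0[G]$ has $C'\cap A'_{t_i}$ positive. We need
$\beta_i\in Y$. By \eqref{avoid}, it is enough to show that $A=A'_{t_i}\setminus Y$
is null. If not, then since $A\s Z_{L_0}\cap A_*$, there is a reduction $Y'\s A_*$ of
$A$ to $L_0$. By richness and elementarity, there is a suitable pair
$(C,C')\in L_0[G]$ of subsets of $Y'$. Both $C$ and $C'$ have positive intersection
with $A$. The latter gives $C\s Y$, which contradicts the former.

\smallskip
\emph{Step 2: joining the new virtual points to the $\beta_i$.}
Put $E=E_k$. For $t\in T_q$ let $A''_t=A'_t\cap A^q_t$. This is positive because
$A^{\bar q}_t$ is a reduction of $A^q_t$.

Now fix $t\in T_{q'}\setminus T_q$. Let $B_0=A'_t\cap C'_i$ if $t=t_i$, and
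$B_0=A'_t$ if $t\notin\{t_1,\dots,t_k\}$. Then $B_0\in M[G]$ is positive. For each
$j$ there is $W_j\in M[G]$ such that $\beta_j\in W_j$ and $(W_j,B_0)$ is $E$-good:
take $W_j=C_j$ if $t=t_j$, and $W_j=A'_{t_j}$ otherwise, using (Q4) for $q'$.

Let $M=M_0\in\dots\in M_m$ list $\cN_q\setminus M$. Put
$J_l=F_q\cap(M_{l+1}\setminus M_l)$ for $l<m$, and $J_m=F_q\setminus M_m$. These sets
cover $\{\beta_1,\dots,\beta_k\}$, and each has at most one element by (Q1). For
$l\le m$ define
\[
B_{l+1}=\begin{cases}
B_l\cap Z_{M_l}&\text{if }J_l=\emptyset,\\
B_l\cap Z_{M_l}\cap E(\beta_j)&\text{if }J_l=\{\beta_j\}.
\end{cases}
\]
Suppose that $B_l$ is positive and belongs to $M_l[G]$. Then $B_{l+1}$ is positive,
by Lemma~\ref{trace}(a) in the first case, and by \eqref{win} for $M_l$ and the pair
$(W_j,B_l)$ in the second. If $l<m$, then also $B_{l+1}\in M_{l+1}[G]$. So
$A''_t=B_{m+1}$ is positive.

For every $t\in T_{q'}$, all $l\le m$ and all $j$, we now have
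\begin{equation}\label{final}
A''_t\s A'_t\cap Z_{M_l}\cap E(\beta_j),\qquad\text{and}\qquad A''_{t_j}\s C'_j .
\end{equation}

\smallskip
\emph{Step 3: the common extension.}
Let
\[q''=(\rho,\ E,\ \cN_{q'}\cup\cN_q,\ F_{q'}\cup F_q,\
\langle A''_t:t\in T_{q'}\rangle),\]
where $\rho$ is the rich system of $q$. It is enough to check that $q''$ is a
condition. Its nodes form a chain. Clause (Q1) holds because $M$ separates $F_{q'}$
from the $\beta_i$, and (Q4) is inherited from $q'$.

Define a map $h$ from the vertices of $q''$ to those of $q'$ by $h(\beta_i)=t_i$ and
$h(v)=v$ otherwise. If $h(v)$ lies in a set in the sense of $q'$, then $v$ lies in it
in the sense of $q''$. This gives (Q2) for $A_*$ and for the points of $F_{q'}$, and
(Q3) for the nodes of $q'$. Clause (Q2) for the points $\beta_j$, and (Q3) for the
nodes $M_l$, follow from the same clauses for $q$, the symmetry of $E$, and
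\eqref{final}.

For (Q5), let $v\ne v'$ be outside a node $L$ of $q''$. If $h(v)=h(v')$, then the two
vertices are $\beta_i$ and $t_i$ for some $i$, and $(C_i,C'_i)\in L_0[G]\s L[G]$ is a
witness. Suppose $h(v)\ne h(v')$. If $L\in\cN_{q'}$, use the witness for $h(v),h(v')$
in $q'$. Otherwise $M\s L$, both $h(v)$ and $h(v')$ are virtual, and
$(A'_{h(v)},A'_{h(v')})\in M[G]$ is a witness.
\end{proof}

\section{The induction step}\label{induction}

Let $\gamma\in\Lambda\cup\{\kappa\}$, and assume Propositions~\ref{cap} and~\ref{sg}
for all $\PP_\delta$ with $\delta\in\Lambda\cap\gamma$. The lemmas of the last two
sections are then available at these $\delta$.

\begin{proof}[Proof of Proposition~\ref{cap}]
Let $r$ agree with $u$ below $\beta$. From $\beta$ on, give it the stages, active
stages and bases of $s$. Put
\[
\cC_r=\cC_u\cup\cC_s\cup\{N_l:l\le m\}\cup
\{N_l\cap V_\varepsilon:l\le m,\ \varepsilon\in\Sigma_s,\ \varepsilon>\beta\}.
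\]
Then $\cC_r\cap V_\beta=\cC_u$. Let $\varepsilon\ge\beta$ be a stage of $s$. The
block $\cC_r(\varepsilon)$ consists of $\cC_s(\varepsilon)$ followed by the models
$N_l\cap V_{\varepsilon'}$, where $\varepsilon'$ is the next stage of $s$, or
$\gamma$ if there is none. Since $s\in N_0$, this is an $\in$-chain. Its new members
contain $\varepsilon$, and also the base at $\varepsilon$ if there is one. If
$\varepsilon>0$, their intersections with $V_\varepsilon$ are in $\cC_r$. So (P2)
holds.

If $\beta$ is active, put $r(\beta)=\dot q$. We treat the active stages
$\varepsilon>\beta$ in increasing order. Suppose that $r\res\varepsilon$ is a
condition extending $s\res\varepsilon$, and let $(K,U)$ be the base at $\varepsilon$.
The models $M_l=N_l\cap K$ form an $\in$-chain, since $K\in N_0$ is closed under
$\omega$-sequences. Also $s(\varepsilon)\in M_0$. As
$M_l\cap V_\varepsilon=N_l\cap V_\varepsilon$, the condition $r\res\varepsilon$
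forces each $M_l$ to be a node. Let $r(\varepsilon)\in K$ be a name for
$s(\varepsilon)+M_0+\dots+M_m$. By Lemma~\ref{addnode}, (P3) holds at $\varepsilon$
and $r\res\varepsilon\Vdash r(\varepsilon)\le s(\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sg}]
Let $p\in\PP_\gamma$, let $N\in\cC_p$, and let $\alpha\in N$ be a passive stage of
$p$. Let $\dot D$ be a $\PP_\alpha$-name that $p\res\alpha$ forces to be dense in
$P(N,\alpha)$. It is enough to find an extension of $p$ forcing that the generic
filter meets $\dot D$.

If $N\in V_\varepsilon$ for some stage $\varepsilon$ of $p$, then $p$ itself forces
this, by the induction hypothesis. So assume that $N\in\cC_p(\delta)$, where
$\delta\ge\alpha$ is the largest stage of $p$. Let $N=N_0\in\dots\in N_m$ list
$\cC_p(\delta)\setminus N$.

Take a $\PP_\delta$-generic $G_\delta$ containing $p\res\delta$, and work in
$V[G_\delta]$. Put $D=\dot D^{G_\alpha}$ and $\bar G=G_\delta\cap N$. If $\delta>0$,
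then $N\cap V_\delta\in\cC_{G_\delta}$ by (P2). So, by the induction hypothesis,
$\bar G$ meets every dense subset of $\PP_\delta$ that belongs to $N$. Consequently:
\begin{equation}\label{open}
\text{if an open subset of $\PP_\delta$ belongs to $N$ and meets $G_\delta$, then it
meets $\bar G$.}
\end{equation}

\emph{Step 1: reflecting $p$ into $N$.}
If $\delta$ is active with base $(K,U)$, put $M=N\cap K$ and
$q=p(\delta)^{G_\delta}$. Then $M\in\cN_q$. Let $\beta_i$, $t_i$ $(1\le i\le k)$ and
$\bar q$ be given by Lemma~\ref{amalg}, and fix a name in $M$ for $\bar q$.

Whether or not $\delta$ is active, \eqref{open} gives a condition
$s_0\in P(N,\alpha)$ such that:
\begin{itemize}
\item $\delta$ is its largest stage, $\cC_{s_0}(\delta)=\cC_p(\delta)\cap N$, and
$s_0\res\delta\in\bar G$;
\item if $\delta$ is passive in $p$, it is passive in $s_0$;
\item if $\delta$ is active in $p$, then $s_0$ has the base $(K,U)$ at $\delta$, and
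$s_0(\delta)$ is the chosen name for $\bar q$.
\end{itemize}
Indeed, what is required of $s_0\res\delta$ defines an open set with parameters in
$N$, and this set meets $G_\delta$. Put
\[R=\{s\in P(N,\alpha):s\le s_0\text{ and }s\res\delta\in\bar G\}.\]

\emph{Step 2: $D\cap R$ is dense in $R$.}
This is clear if $\alpha=\delta$. Suppose $\alpha<\delta$, and let $s_1\in R$. The
set
\[\{s\res\delta:s\in D,\ s\le s_1\}\]
belongs to $V[G_\alpha]$. It is dense below $s_1\res\delta$ in
$P(N\cap V_\delta,\alpha)$: given $u\le s_1\res\delta$ in that poset, extend
$u^\frown s_1\in P(N,\alpha)$ to a member of $D$. By the induction hypothesis this
set meets $\bar G$. (To pass from dense sets to sets dense below a member of
$\bar G$, note that $\bar G$ is directed, by \eqref{open}.) So $s_1$ has an extension
in $D\cap R$.

\smallskip
\emph{Step 3: choosing $s\in D\cap R$.}
If $\delta$ is passive, take any $s\in D\cap R$. Suppose that $\delta$ is active, and
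write $q_s=s(\delta)^{G_\delta}$ for $s\in R$. Then $q_s\in M[G_\delta]$ and
$q_s\le\bar q$. We claim that some $s\in D\cap R$ satisfies
\begin{equation}\label{match}
\beta_i\in A^{q_s}_{t_i}\qquad(1\le i\le k).
\end{equation}
We may assume $k>0$. Let $W=V[G_\alpha][\bar G]$ and $g_i=g(M,\beta_i)$. Note that
$\bar G=G_\delta\cap M$, so $\BB_M$, $D$ and $R$ belong to $W$.

We first show that $g_1\times\dots\times g_k$ is generic for $(\BB_M)^k$ over $W$.
Since $\alpha$ is passive and $\delta$ is active, $\alpha<\delta$. Hence
$\alpha\in M\cap V_\delta\s V_{\beta_1}$, and so $W\s V[G_{\beta_1}]$. For $i<k$,
(Q1) gives a node $M'\in\cN_q$ with $\beta_i\in M'$ and $\beta_{i+1}\notin M'$. Then
$M\s M'$, so $g_i$ is determined by $G_\delta\cap M'$. By (Q3),
$M'\cap V_\delta\s V_{\beta_{i+1}}$. Thus $g_i\in V[G_{\beta_{i+1}}]$. By
Lemma~\ref{trace}(b), each $g_i$ is therefore generic over $W[g_1,\dots,g_{i-1}]$, as
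required.

Let $D^*$ be the set of $(\dot A_1,\dots,\dot A_k)\in(\BB_M)^k$ for which there is
$s\in D\cap R$ with $\dot A_i^{G_\delta}\s A^{q_s}_{t_i}$ for all $i$. These
inclusions are decided by $\bar G$, so $D^*\in W$. Fix a tuple in
$g_1\times\dots\times g_k$ naming the sets $A^{\bar q}_{t_i}$. We check that $D^*$ is
dense below it. Let $A_i\s A^{\bar q}_{t_i}$ be positive sets in $M[G_\delta]$.
Shrinking each $A^{\bar q}_{t_i}$ to $A_i$ gives a condition $q_1\le\bar q$ in
$M[G_\delta]$. By \eqref{open} there is $s_1\in R$ with $q_{s_1}=q_1$. By Step~2 it
has an extension $s\in D\cap R$. Names in $M$ for the sets $A^{q_s}_{t_i}\s A_i$ form
a member of $D^*$.

So $g_1\times\dots\times g_k$ meets $D^*$, which gives $s\in D\cap R$ satisfying
\eqref{match}. By Lemma~\ref{amalg}(b), $q_s$ and $q$ have a common extension. Let
$\dot q\in K$ be a name for it.

\smallskip
\emph{Step 4: amalgamating $s$ and $p$.}
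Choose $u\in G_\delta$ below $p\res\delta$ and $s\res\delta$ that forces
$s\in\dot D$ and, in the active case, $\dot q\le s(\delta),p(\delta)$. By (P2) and
(P3) for $p$, Proposition~\ref{cap} applies to $s$, the models $N_0,\dots,N_m$, the
stage $\delta$, and $u$, with $\dot q$ in the active case. Let $r\le s$ be the
resulting condition. The models in $\cC_p(\delta)\cap N$ belong to $\cC_s$, and the
other models in $\cC_p(\delta)$ are the $N_l$. Hence $r\le p$, and $r$ forces that
$s$ is in both $\dot D$ and the generic filter.
\end{proof}

\section{Rich systems from colorings}

We return to the setting of Sections~\ref{ideal} and~\ref{clique}. Let
$c:[\delta]^2\to\omega$ be in $K[G]$, and put $E^i=c^{-1}\{i\}$.

\begin{lem}\label{sat}
For all positive $A,B$ there are positive $A'\s A$ and $B'\s B$ and colors $i,j$ such
that $(A',B')$ is $E^i$-saturated and $(B',A')$ is $E^j$-saturated.
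\end{lem}

\begin{proof}
Saturation passes to subpairs, so it is enough to obtain the first conclusion and
then repeat the argument with the sides exchanged.

Choose a node $M$ with $c,A,B\in M[G]$, and a point $\beta\in A\cap\Gamma_M$. The set
$B\cap\Gamma_M$ is positive, so $E^i(\beta)\cap B\cap\Gamma_M$ is positive for some
$i$. Let $B_0\s B$ be a reduction of this set to $M$. Then $E^i(\beta)\cap B'$ is
positive for every positive $B'\s B_0$ in $M[G]$.

Suppose that no pair $(A',B_0)$ with $A'\s A$ is $E^i$-saturated. Let $\mathcal D$ be
the family of positive $A'$ for which there is a positive $B'\s B_0$ with
$E^i(\xi)\cap B'$ null for all $\xi\in A'$. Then $\mathcal D$ is dense below $A$. By
Lemma~\ref{trace}(b), $\beta$ belongs to some $A'\in\mathcal D\cap M[G]$. The
corresponding $B'$ can be chosen in $M[G]$, a contradiction.
\end{proof}

\begin{lem}\label{finite}
If $c$ has finite range, there are $A_*$, $i$, $j$ such that $(A_*,\{E^i\cup E^j\})$
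is a rich system.
\end{lem}

\begin{proof}
Otherwise, for each pair $(i,j)$ of colors, every positive set has a positive subset
that contains no $(E^i\cup E^j)$-good pair. Shrinking finitely many times gives a
positive set $A$ with this property for all $(i,j)$. This contradicts
Lemma~\ref{sat} for the pair $(A,A)$.
\end{proof}

\begin{lem}\label{countable}
Let $\langle x_\xi:\xi<\delta\rangle\in K[G]$ be an injective sequence in $2^\omega$,
with associated partition $\pi$. For a finite partial function $\tau$ from
$2^{<\omega}$ to $\omega$, let
\[E_\tau=\{e\in[\delta]^2:\pi(e)\in\dom\tau\text{ and }c(e)=\tau(\pi(e))\}.\]
Let $\cE$ be the set of all the graphs $E_\tau$. Then $(\delta,\cE)$ is a rich
system.
\end{lem}

\begin{proof}
Let $\tau$ and a positive $A$ be given. For $z\in2^{<\omega}$ put
$A[z]=\{\xi\in A:z\s x_\xi\}$. Choose $z_0$, longer than all members of $\dom\tau$,
with $A[z_0]$ positive. There is $z\supseteq z_0$ such that both $A[z^\frown0]$ and
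$A[z^\frown1]$ are positive. Otherwise the $z\supseteq z_0$ with $A[z]$ positive
would form a single branch, and $A[z_0]$ would be the union of countably many null
sets and at most one point.

By Lemma~\ref{sat}, find $A_0\s A[z^\frown0]$ and $A_1\s A[z^\frown1]$ such that
$(A_0,A_1)$ is $E^i$-saturated and $(A_1,A_0)$ is $E^j$-saturated. Extend $\tau$ to
$\tau'$ by $\tau'(z^\frown0)=i$ and $\tau'(z^\frown1)=j$. For $\xi\in A_0$, the set
$E_{\tau'}(\xi)$ contains every $\eta>\xi$ in $E^i(\xi)\cap A_1$. For $\xi\in A_1$,
it contains every $\eta>\xi$ in $E^j(\xi)\cap A_0$. Bounded sets are null, so
$(A_0,A_1)$ is $E_{\tau'}$-good.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Fix a regular $\chi>2^\kappa$. Measurability is used to provide enough bases.

\begin{lem}\label{reflect}
For every $Y\s V_\kappa$ there are arbitrarily large $\delta\in\Lambda$ with a base
$(K,U)$ such that $Y\cap V_\delta\in K$ and
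$(V_\delta,\in,\PP_\delta,Y\cap V_\delta)\prec(V_\kappa,\in,\PP,Y)$.
\end{lem}

\begin{proof}
Let $U^*$ be a normal measure on $\kappa$, with ultrapower map $j$. Take an
elementary submodel of $H(\chi)$ of size $\kappa$, closed under $\omega$-sequences,
that includes $V_\kappa\cup\{V_\kappa,\PP,Y,U^*\}$. Its transitive collapse $K^*$
contains $V_\kappa$, $\PP$ and $Y$, and satisfies that $\kappa$ carries a normal
measure. The ultrapower is closed under $\kappa$-sequences, so it contains $K^*$ and
sees that $K^*$ has size $\kappa$ and is closed under $\omega$-sequences. Also
$j(\PP)\cap V_\kappa=\PP$, $j(Y)\cap V_\kappa=Y$, and $(V_\kappa,\in,\PP,Y)$ is an
elementary substructure of its image under $j$. By \L o\'s's theorem, the set of
$\delta$ as required is in $U^*$.
\end{proof}

We apply this as follows. Let $\dot y$ be a $\PP$-name for a function into $\kappa$
whose domain is a fixed subset of $V_\kappa$ in $V$. Let
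$Y=\{(p,a,\xi):p\Vdash\dot y(a)=\xi\}$, and take $\delta$ and $(K,U)$ as in the
lemma. For each $a\in V_\delta$ in the domain, the conditions of $\PP_\delta$ that
force a value below $\delta$ for $\dot y(a)$ are dense in $\PP_\delta$. So we can
read off from $Y\cap V_\delta$ a $\PP_\delta$-name $\dot y_\delta\in K$ such that,
for every $\PP$-generic $G$,
\begin{equation}\label{capture}
\text{if $\delta$ is a stage of $G$, then
$\dot y^G\res V_\delta=\dot y_\delta^{G_\delta}$, and this function takes values
below $\delta$.}
\end{equation}
The same can be done for finitely many names at once.

\begin{lem}
$\PP$ preserves $\aleph_1$ and forces $2^{\aleph_0}=\aleph_2=\kappa$.
\end{lem}

\begin{proof}
Let $G$ denote the generic filter. If $N^*\prec H(\chi)$ is countable and
$p,\PP\in N^*$, then by Proposition~\ref{cap} we can add $N^*\cap V_\kappa$ to $p$.
By Proposition~\ref{sg} the result is $(N^*,\PP)$-generic. So $\PP$ is proper and
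preserves $\aleph_1$.

Any $\delta\in\Lambda$ above a given condition can be added as a passive stage. So by
\eqref{capture} and density, every function from $\omega_1$ to $\kappa$ in $V[G]$ is
bounded, and every real lies in $V[G_\delta]$ for some passive stage $\delta$. In
particular there are at most $|\kappa|$ reals.

By density, there are arbitrarily large consecutive elements
$\varepsilon<\varepsilon'$ of $\Lambda$ that are both stages of $G$. The models
$N\in\cC_G\cap V_{\varepsilon'}$ with $\varepsilon\in N$ form an $\in$-chain, since
any two of them lie in one block of some condition. Each has only countably many
predecessors in this chain, so the chain has size at most $\aleph_1$. By
Proposition~\ref{cap} and density, it covers $\varepsilon'$. Thus all ordinals below
$\kappa$ have size at most $\aleph_1$, and $\kappa=\aleph_2$.

Suppose that CH holds in $V[G]$. Then all reals lie in $V[G_\alpha]$ for a single
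passive stage $\alpha$. By density, there is a countable $N^*\prec H(\chi)$ in $V$
with $\alpha,\PP\in N^*$ and $N=N^*\cap V_\kappa\in\cC_G$. The set $G\cap N$ is coded
by a real, so $D=P(N,\alpha)\setminus G$ belongs to $V[G_\alpha]$. Bases exist at
arbitrarily large $\delta$, and $\QQ$ is always nonempty. So every condition can be
extended by adding some new top stage $\delta$ either as a passive or as an active
stage. By elementarity, every $s\in P(N,\alpha)$ has two such extensions in
$P(N,\alpha)$, and they are not both in $G$. Hence $D$ is dense in $P(N,\alpha)$,
contrary to Proposition~\ref{sg}.
\end{proof}

It remains to find the homogeneous sets. Let $p\in\PP$ force that
$\dot c:[\kappa]^2\to\nu$, where $\nu\le\omega$, and that $\dot x$ is an injective
$\kappa$-sequence in $2^\omega$. View $\dot x$ as a function on
$\kappa\times\omega$. Choose $\delta$ with $p\in V_\delta$, a base $(K,U)$, and names
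$\dot c_\delta,\dot x_\delta\in K$ as in \eqref{capture}. By the elementarity in
Lemma~\ref{reflect}, $p$ forces in $\PP_\delta$ that $\dot c_\delta$ is a coloring
$[\delta]^2\to\nu$ and that $\dot x_\delta$ is an injective $\delta$-sequence in
$2^\omega$.

Extending $p$ within $\PP_\delta$ if necessary, fix names $\dot\rho,\dot E\in K$ such
that $p$ forces that $\dot\rho=(A_*,\cE)$ is a rich system, given by
Lemma~\ref{finite} if $\nu$ is finite and by Lemma~\ref{countable} if $\nu=\omega$,
and that $\dot E\in\cE$. Obtain $s\le p$ by adding $\delta$ as an active stage with
base $(K,U)$, where $s(\delta)$ names
$(\dot\rho,\dot E,\emptyset,\emptyset,\emptyset)$.

Take a countable $N^*\prec H(\chi)$ with $s,\PP\in N^*$. Put $N=N^*\cap V_\kappa$ and
$M=N\cap K$. By Proposition~\ref{cap} there is $u\le p$ in $\PP_\delta$ with
$N\cap V_\delta\in\cC_u$. Then $u$ forces that $M$ is a node and that $Z_M\cap A_*$
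is positive. Let $\dot q\in K$ name
\[(\dot\rho,\ \dot E,\ \{M\},\ \{\min(Z_M\cap A_*)\},\ \emptyset).\]
The condition $u$ forces that this is a member of $\QQ$ extending $s(\delta)$. By
Proposition~\ref{cap} there is $r\le s$ with $N\in\cC_r$ and $r(\delta)=\dot q$.

Let $G$ be generic with $r\in G$. The conditions $r'(\delta)^{G_\delta}$, for
$r'\in G$ having $\delta$ as a stage, form a directed subset of $\QQ$. Let $H$ be the
union of their sets of points. Then $H\in N^*[G]$. If $H$ were countable, it would be
contained in $N^*[G]\cap\delta=N^*\cap\delta=M\cap\delta$. But $H$ contains a member
of $Z_M$, and $Z_M$ is disjoint from $M$. So $H$ is uncountable. By (Q2),
\[\text{for every finite $F\s H$ there is $E\in\cE$ with $[F]^2\s E$.}\]
By \eqref{capture}, the coloring and the sequence used to define $\cE$ are the
restrictions to $\delta$ of $c=\dot c^G$ and $\dot x^G$.

Suppose that $\nu=\omega$. Any two pairs from $H$ belong to a common $E_\tau$. So two
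pairs from $H$ with the same $\pi$-value have the same color, which means that $H$ is
$c$-homogeneous over $\pi$. By density, this proves (b).

Suppose that $\nu$ is finite. Then $[H]^2\s E^i\cup E^j$, so $c$ takes at most two
values on $[H]^2$. By density, $\aleph_2\to[\aleph_1]^2_{n,2}$ holds in the extension
for every finite $n$. Finally, given a finite coloring $c$, apply this relation to
the coloring $e\mapsto(c(e),\sigma(e))$. The partition $\sigma$ takes both values on
the resulting uncountable set, because $2^\omega$ has no lexicographically monotone
sequence of length $\omega_1$. Hence $c$ is a function of $\sigma$ on that set. This
proves (a). \qed

\begin{thebibliography}{99}

\bibitem{EP} T. F. Bloom, \emph{Erd\H os Problem \#474},
\texttt{https://www.erdosproblems.com/474}.

\bibitem{CKS} W. Chen-Mertens, M. Kojman and J. Stepr\=ans, \emph{Strong colorings
over partitions}, Bull. Symb. Log. 27 (2021), 67--90.

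\bibitem{EH} P. Erd\H os and A. Hajnal, \emph{Unsolved problems in set theory}, in:
Axiomatic Set Theory, Proc. Sympos. Pure Math. XIII, Part I, Amer. Math. Soc., 1971,
17--48.

\bibitem{GS} F. Galvin and S. Shelah, \emph{Some counterexamples in the partition
calculus}, J. Combin. Theory Ser. A 15 (1973), 167--174.

\bibitem{KRS1} M. Kojman, A. Rinot and J. Stepr\=ans, \emph{Ramsey theory over
partitions I: Positive Ramsey relations from forcing axioms}, arXiv:2102.07241.

\bibitem{KRS2} M. Kojman, A. Rinot and J. Stepr\=ans, \emph{Ramsey theory over
partitions II: Negative Ramsey relations and pump-up theorems}, arXiv:2204.14101.

\bibitem{Mi} W. J. Mitchell, \emph{$I[\omega_2]$ can be the nonstationary ideal on
$\mathrm{Cof}(\omega_1)$}, Trans. Amer. Math. Soc. 361 (2009), 561--601.

\bibitem{Ne} I. Neeman, \emph{Forcing with sequences of models of two types}, Notre
Dame J. Form. Log. 55 (2014), 265--298.

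\bibitem{RT} D. Raghavan and S. Todorcevic, \emph{Proof of a conjecture of Galvin},
Forum Math. Pi 8 (2020), e15.

\bibitem{Sh88} S. Shelah, \emph{Was Sierpi\'nski right? I}, Israel J. Math. 62
(1988), 355--380.

\bibitem{Sh00} S. Shelah, \emph{Was Sierpi\'nski right? IV}, J. Symbolic Logic 65
(2000), 1031--1054.

\bibitem{Sh26} S. Shelah, \emph{Consistency of square bracket partition relation},
arXiv:2601.02923 (2026).

\bibitem{Si} W. Sierpi\'nski, \emph{Sur un probl\`eme de la th\'eorie des relations},
Ann. Scuola Norm. Sup. Pisa (2) 2 (1933), 285--287.

\bibitem{To87} S. Todorcevic, \emph{Partitioning pairs of countable ordinals}, Acta
Math. 159 (1987), 261--294.

\bibitem{To94} S. Todorcevic, \emph{Some partitions of three-dimensional
combinatorial cubes}, J. Combin. Theory Ser. A 68 (1994), 410--437.

\end{thebibliography}

\end{document}
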